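\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\HH{\mathbb{H}}
\def\OO{\mathcal{O}}\def\YY{\mathcal{Y}}\def\pp{\mathfrak{p}}\def\wt{\widetilde}
\def\cp{\mathbb{CP}^2}\def\cpb{\overline{\mathbb{CP}^2}}
\newtheorem{main}{Theorem}
\newtheorem{coro}[main]{Corollary}
\newtheorem{propo}[main]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The negative Yamabe invariants of 4-manifolds are not discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Yamabe invariant of a class of closed $4$-manifolds obtained by joining the singular points of orbifolds in pairs. In particular, for every large prime $p\equiv1\pmod{120}$ we find a closed oriented $4$-manifold with Yamabe invariant $-4\pi\sqrt{2(2/15-1/p)}$. Thus the negative Yamabe invariants in dimension four do not form a discrete set. We show that they have accumulation points of every finite order.
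\end{abstract}

\maketitle

\section{Introduction}

When the Yamabe invariant $Y(M)$ of a closed manifold is negative, it measures the least volume that $M$ can have under a lower bound on the scalar curvature. The set of its values depends on the dimension. For surfaces this set is discrete, by the Gauss--Bonnet theorem. For a closed hyperbolic $3$-manifold, Perelman's work gives $Y=-6\,\mathrm{Vol}^{2/3}$ (see \cite{KL}). By the J{\o}rgensen--Thurston theory \cite{Th} these volumes accumulate, and they have order type $\omega^\omega$. In dimension four, the volumes of hyperbolic manifolds and of negative K\"ahler--Einstein manifolds are again discrete. This raises the question whether
$$\YY=\Big\{\frac{Y(M)^2}{32\pi^2}\ :\ M \text{ a closed oriented $4$-manifold with } Y(M)<0\Big\}$$
is a closed discrete subset of $\RR$, or has accumulation points.

LeBrun \cite{L1,L2} showed that a complex surface of general type contributes to $\YY$ the number $c_1^2$ of its minimal model. His result was extended to various connected sums by Petean \cite{Pe}, Ishida--LeBrun \cite{IL} and Ishida--Sasahira \cite{IS}. \c{S}uvaina \cite{Su} extended it to rational blowdowns, many of which carry no complex structure. All of these computations produce integers. Negative Yamabe invariants of exotic smoothings of connected sums of $S^1\times S^3$ are discussed in the recent preprint \cite{H}. We know of no earlier result that decides the question above.

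Our starting point is the method of \cite{Su}. One takes a K\"ahler--Einstein orbifold and replaces its singular points by small asymptotically locally Euclidean (ALE) spaces with zero scalar curvature. Seiberg--Witten theory then shows that the resulting metrics are asymptotically optimal, so the Yamabe invariant of the manifold is read off from the volume of the orbifold. Volumes of K\"ahler--Einstein orbifolds are known to accumulate \cite{Bl,AL}. However, the ALE spaces in \cite{Su} only fit singularities for which $c_1^2$ is an integer. We use ALE spaces with two ends instead, and we apply Seiberg--Witten theory on a finite cover.

In this paper an \emph{orbifold} is closed, oriented and four-dimensional, with finitely many singular points and cyclic local groups. It is \emph{balanced} if its singular points can be split into pairs whose local models differ by a reversal of orientation. Joining the points of each pair gives a closed oriented manifold, which we call an \emph{orbifold sum} (see Sect.~\ref{sum}). An orbifold \emph{collapses} if it has metrics with scalar curvature uniformly bounded below and volume tending to zero. A closed connected symplectic $4$-manifold is \emph{admissible} if $\chi_h=(\chi+\tau)/4$ is positive and even, and $c_1\cup a\cup b=0$ for all integral classes $a,b$ of degree one.

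\begin{main}\label{general}
Let $X$ be the disjoint union of the following orbifolds:
\begin{itemize}
\item[(1)] $Z/G$, where $Z$ is an admissible complex surface with ample canonical bundle and $G$ is a group of automorphisms of order $d$;
\item[(2)] an orbifold $V$ which collapses, and which has an orbifold covering of degree $d$ by an admissible symplectic manifold with $c_1^2=0$;
\item[(3)] finitely many quotients of $\cpb$ by isometry groups whose orders divide $d$.
\end{itemize}
If $X$ is balanced, then every orbifold sum $M$ of $X$ satisfies
$$Y(M)=-4\pi\sqrt{2c_1^2(Z)/d}.$$
\end{main}

The difficulty in using this theorem is to balance $X$ while $c_1^2(Z)/d$ stays bounded and the local groups grow. We do this with Hilbert modular surfaces.

\begin{main}\label{values}
For every $n\geq1$ there are positive rational numbers $a_n,c_n$ with the following property. For all sufficiently large primes $p_1,\dots,p_n\equiv1\pmod{120}$, there is a closed connected oriented $4$-manifold $M$ with
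$$Y(M)=-4\pi\sqrt{2\Big(a_n-c_n\sum_{i=1}^n\frac1{p_i}\Big)}.$$
Moreover, $a_1=\frac2{15}$, $c_1=1$, and $a_n\to\infty$.
\end{main}

\begin{coro}\label{accum}
The set $\YY$ has accumulation points of every finite order, the number $\frac2{15}$ being an accumulation point. It contains a subset of order type $\omega^\omega$.
\end{coro}

\begin{rmk}
The fundamental groups and Betti numbers of our manifolds vary with the primes. We make no claim about simply connected manifolds, or about a fixed homeomorphism type.
\end{rmk}

The orbifold $V$ supplies singular points without contributing to the Yamabe invariant. It is provided by the following proposition.

\begin{propo}\label{supply}
Let $p_1,\dots,p_n\geq5$ be primes and let $d$ be a common multiple of the numbers $2p_i$. There is an orbifold $V$ as in Theorem \ref{general}(2) whose singular set consists, for each $i$, of $(p_i-1)/2$ points of type $\frac1{p_i}(1,-1)$.
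\end{propo}

Seiberg--Witten theory gives the curvature bound through Theorem \ref{bound} below. The idea of applying such bounds on a finite cover appears in \cite{L3}, and the Yamabe invariant of connected sums at orbifold points was studied by Akutagawa \cite{Ak}.

\section{The orbifold sum surgery}\label{sum}

A point has type $\frac1r(1,q)$ if it is modeled on $\CC^2/\ZZ_r$ with the complex orientation, where a generator acts by $(\zeta,\zeta^q)$, $\zeta=e^{2\pi i/r}$, and $q$ is a unit modulo $r$. Exchanging the coordinates shows that $\frac1r(1,q)$ and $\frac1r(1,q^{-1})$ are the same type. Two points are \emph{dual} if an orientation-reversing linear isometry of $\RR^4$ conjugates one local group to the other. The map $(z,w)\mapsto(z,\bar w)$ shows that $\frac1r(1,q)$ is dual to $\frac1r(1,-q)$.

A collection of points is balanced if it can be partitioned into dual pairs. Removing a dual pair from a balanced collection leaves it balanced, because the former partners of the two points are dual to each other.

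Let $X$ be a balanced orbifold, possibly disconnected. We delete a small conical neighborhood of each singular point, and we identify the boundaries in each pair by an orientation-reversing isometry as above. If the result is disconnected, we take the connected sum of its components. This last step is the same operation, performed at points with trivial local group. The closed connected oriented manifold obtained in this way is an \emph{orbifold sum} of $X$.

\begin{prop}\label{cover}
Let $M$ be an orbifold sum of $X$. Let $\wt X\to X$ be an orbifold covering by a manifold, of degree $d$ over every component of $X$. Assume that some component has connected preimage. Then $M$ has a $d$-fold cover diffeomorphic to the connected sum of all the components of $\wt X$ and some number of copies of $S^1\times S^3$.
\end{prop}

\begin{proof}
The preimage of a link $S^3/\ZZ_r$ consists of $d/r$ copies of $S^3$. For each pair of links which are identified in $M$, choose a bijection between the two sets of spheres, and lift the identification to each pair of spheres. This gives a $d$-fold cover $\wt M\to M$. Every component of $\wt M$ maps onto $M$, so it meets the connected preimage in the statement. Hence $\wt M$ is connected. It is obtained from $\wt X$ by removing balls and gluing their boundaries in pairs by orientation-reversing isometries, so it has the stated form.
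\end{proof}

The cover need not be normal, so the deck groups of the different components need not be related.

Next we describe the relation that lets us balance our examples. Let $p$ be an odd prime. For $q\in\FF_p\setminus\{0,1\}$, let $W_{p,q}$ be the quotient of $\cpb$ by
$$[z_0:z_1:z_2]\mapsto[z_0:\zeta z_1:\zeta^qz_2].$$
We abbreviate $\frac1p(1,q)$ to $(q)$. The weights at the three fixed points are $(1,q)$, $(-1,q-1)$ and $(-q,1-q)$. After the reversal of orientation, the singular points of $W_{p,q}$ therefore have types
\begin{equation}\label{triple}
(-q),\qquad(q-1),\qquad(q^{-1}-1).
\end{equation}
This is the three-term relation for Manin symbols. Its connection with fixed points of cyclic actions is known from the work of Kontsevich, Pestun and Tschinkel \cite{KPT}.

\begin{prop}\label{balance}
Let $e\in\FF_p$ satisfy $e^2=e+1$, and let $0\leq c\leq m$ be integers. A collection of $c$ points of type $(-e^2)$ and $3m$ points of type $(-1)$ becomes balanced after adding the singular points of finitely many orbifolds $W_{p,q}$.
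\end{prop}

\begin{proof}
As $q$ runs through $\FF_p\setminus\{0,1\}$, each of the three entries of \eqref{triple} runs once through $\FF_p\setminus\{0,-1\}$. Take $m$ copies of every $W_{p,q}$, together with the $3m$ points of type $(-1)$. Every nonzero element of $\FF_p$ now occurs $3m$ times, so the collection is balanced.

We have $e^2\neq0,1$, and the singular points of $W_{p,e^2}$ have types $(-e^2)$, $(e)$ and $(-e^{-1})=(-e)$. Replace $c$ copies of $W_{p,e^2}$ by the $c$ given points of type $(-e^2)$. This only removes $c$ dual pairs.
\end{proof}

\section{Scalar curvature estimates and the Yamabe invariant}

For a metric $g$ on a closed connected $4$-manifold $M$, the Yamabe constant is
$$Y(M,[g])=\inf_{u>0}\frac{\int_M(6|\nabla u|^2+su^2)\,d\mu}{\big(\int_Mu^4\,d\mu\big)^{1/2}},$$
and $Y(M)$ is the supremum of these constants over all metrics. We write $s_-=\max(-s,0)$. The following criterion is standard; compare \cite{L2}.

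\begin{prop}\label{criterion}
Let $\kappa>0$. Suppose that every metric on $M$ satisfies $\int s^2d\mu\geq\kappa^2$, and that $\inf_g\int s_-^2d\mu\leq\kappa^2$. Then $Y(M)=-\kappa$.
\end{prop}

\begin{proof}
H\"older's inequality gives $Y(M,[g])\geq-\|s_-\|_{L^2}$, so $Y(M)\geq-\kappa$. Since $M$ has no scalar-flat metric, no Yamabe constant is zero. The Yamabe constant is continuous in $g$ and takes negative values, so it is always negative. A Yamabe minimizer then satisfies $Y(M,[g])^2=\int s^2d\mu\geq\kappa^2$.
\end{proof}

\subsection{The lower bound}
We use the following result of Ishida and Sasahira. It extends to $b_1>0$ the estimate of Ishida and LeBrun \cite{IL}, which rests on Bauer's connected sum theorem \cite{Ba}.

\begin{thm}[\cite{IS}]\label{bound}
Let $S_1,S_2$ be closed almost complex $4$-manifolds. Assume that each of them satisfies:
\begin{itemize}
\item[(1)] $b^+>1$ and $b^+-b_1\equiv3\pmod 4$;
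\item[(2)] the Seiberg--Witten invariant of the canonical spin$^c$ structure is odd;
\item[(3)] $\frac12\langle c_1\cup a\cup b,[S_i]\rangle$ is even for all $a,b\in H^1(S_i;\ZZ)$.
\end{itemize}
Let $N$ be a closed oriented $4$-manifold with $b^+(N)=0$. Then every metric on $S_1\#S_2\#N$ satisfies
$$\int s^2d\mu\geq32\pi^2\big(c_1^2(S_1)+c_1^2(S_2)\big).$$
\end{thm}

An admissible symplectic manifold satisfies these hypotheses. Indeed, $b^+-b_1=2\chi_h-1$ gives (1), Taubes' theorem \cite{Ta} gives (2), and (3) follows from the definition.

\subsection{The minimizing metrics}
The next gluing follows \cite{L1,Su}, with a two-ended space in place of the rational homology ball.

\begin{prop}\label{glue}
Let $M$ be an orbifold sum of $X$, and let $g$ be an orbifold metric on $X$. There are metrics $g_\rho$ on $M$ with
$$\limsup_{\rho\to0^+}\int_M(s_{g_\rho})_-^2\,d\mu_{g_\rho}\leq\int_X(s_g)_-^2\,d\mu_g.$$
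\end{prop}

\begin{proof}
Let $x,x'$ be a pair of points to be joined, and let $\RR^4/\ZZ_r$ be the cone at $x$. Denote the Euclidean metric by $g_0$. On $(\RR^4\setminus\{0\})/\ZZ_r$ consider the Schwarzschild metric
$$h_\rho=\big(1+\rho^4|z|^{-2}\big)^2g_0.$$
It is scalar-flat, since $1+\rho^4|z|^{-2}$ is harmonic. The inversion $z\mapsto\rho^4z/|z|^2$ is an orientation-reversing isometry which exchanges its two ends. So one end is asymptotic to the cone at $x$, and the other to the cone at $x'$.

Use geodesic coordinates for $g$ at $x$. On the annulus $\rho\leq|z|\leq2\rho$, the Euclidean derivatives of order $k\leq2$ of both $g-g_0$ and $h_\rho-g_0$ are $O(\rho^{2-k})$. Interpolate between $h_\rho$ and $g$ on this annulus by a fixed cutoff function of $|z|/\rho$. The resulting metric has curvature bounded independently of $\rho$ on the annulus, whose volume is $O(\rho^4)$. Do the same at $x'$ with the other end, and repeat for all pairs.

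We obtain a metric on $M$ which equals $g$ away from the necks and is scalar-flat inside them. The annuli contribute $O(\rho^4)$ to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The orbifold $X$ has a covering of degree $d$ consisting of $Z$, the given cover $\wt V$ of $V$, and copies of $\cpb$. By Proposition \ref{cover}, $M$ has a $d$-fold cover of the form
$$Z\#\wt V\#k\cpb\#l(S^1\times S^3).$$
Applying Theorem \ref{bound} to pulled-back metrics, we see that every metric on $M$ satisfies $\int s^2d\mu\geq32\pi^2c_1^2(Z)/d$.

By the theorem of Aubin and Yau, $Z$ has a unique K\"ahler--Einstein metric with $\mathrm{Ric}=-g$. It is $G$-invariant, and on $Z/G$ it has $\int s^2d\mu=32\pi^2c_1^2(Z)/d$. On the quotients of $\cpb$ we use the Fubini--Study metric, for which $s_-=0$. On $V$ we use the collapsing metrics, for which $\int s_-^2d\mu\to0$. Propositions \ref{glue} and \ref{criterion} complete the proof.
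\end{proof}

\section{A family of examples from modular surfaces}

\subsection{Hilbert modular surfaces}
Let $\epsilon=(1+\sqrt5)/2$, $R=\ZZ[\epsilon]$ and $\Gamma=PSL_2(R)$. A prime on an element or ideal denotes its Galois conjugate. We recall some classical facts about the action of $\Gamma$ on $\HH^2=\HH\times\HH$; see \cite{Hi,vdG}.

The quotient has orbifold Euler characteristic $\frac1{15}$. It has six singular points, of types
\begin{equation}\label{six}
\tfrac12(1,1),\quad\tfrac12(1,1),\quad\tfrac13(1,1),\quad\tfrac13(1,-1),\quad\tfrac15(1,2),\quad\tfrac15(1,-2).
\end{equation}
These form a balanced collection. There is one cusp, whose stabilizer consists of the maps $z\mapsto\epsilon^{2j}z+\beta$ with $j\in\ZZ$ and $\beta\in R$. Adding the cusp gives a normal projective surface $X^*$. We fix $w\geq1$ such that the modular forms of weight $2w$ embed $X^*$ in a projective space, and we denote the hyperplane bundle by $H$.

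Let $p\equiv1\pmod{120}$ be prime. Then $pR=\pp\pp'$, and $\pp$ has a totally positive generator $\varpi$. Let $\Gamma(\pp)$ be the kernel of the reduction $\Gamma\to G_p=PSL_2(\FF_p)$, and put
$$d_p=|G_p|=p(p^2-1)/2.$$
The group $\Gamma(\pp)$ acts freely on $\HH^2$: if $t$ is the trace of an elliptic element, then $t\pm2$ has nonzero norm less than $16$, and so is not in $\pp$.

Let $Z_p$ be the compactification of $\HH^2/\Gamma(\pp)$ by the minimal resolutions of its cusps. Let $D$ be the divisor at infinity and $L=K_{Z_p}+D$. The group $G_p$ acts on $Z_p$, transitively on the cusps. The natural map $Z_p\to X^*$ pulls $H$ back to $wL$, so $L$ is nef and is trivial on the components of $D$.

\begin{prop}\label{hilbert}
With this notation:
\begin{itemize}
\item[(1)] The singular points of $Z_p/G_p$ are the six points \eqref{six} and one point of type $\frac1p(1,-e^2)$, where $e\in\FF_p$ satisfies $e^2=e+1$.
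\item[(2)] $L^2=\frac2{15}d_p$, $D^2=-d_p/p$, $b_1(Z_p)=0$, and $\chi(\OO_{Z_p})=d_p/60$ is even.
\item[(3)] If $p>5w^2$, then $K_{Z_p}$ is ample.
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $k$ be the order of $\epsilon^2$ modulo $\pp$. Since $\epsilon^4-1$ has norm $-5$, we have $k\geq3$. The stabilizer of the cusp $\infty$ in $\Gamma(\pp)$ is $\pp\rtimes\langle\epsilon^{2k}\rangle$, so its stabilizer in $G_p$ is $(R/\pp)\rtimes\ZZ_k$.

The elements $v_j=\varpi\epsilon^{2j}$ satisfy $v_{j-1}+v_{j+1}=3v_j$, and any two consecutive ones form a basis of $\pp$. Hirzebruch's resolution of the cusp is therefore a cycle of $k$ rational curves of self-intersection $-3$. Coordinates $(u,v)$ at the $j$-th node are given by
\begin{equation}\label{chart}
2\pi iz_1=v_j\log u+v_{j+1}\log v,\qquad 2\pi iz_2=v_j'\log u+v_{j+1}'\log v.
\end{equation}
Elements of the stabilizer outside $R/\pp$ rotate the cycle nontrivially, and have no fixed points on it.

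Now let $\beta\in R\setminus\pp$, and write $p\beta=xv_j+yv_{j+1}$ with $x,y\in\ZZ$ not both divisible by $p$. Translation by $\beta$ acts by $(u,v)\mapsto(\zeta^xu,\zeta^yv)$. Dividing the equation by $v_j$ gives $x+y\epsilon^2\in\pp'$. Hence $x\equiv-e^2y\pmod p$, where $e$ is the residue of $\epsilon$ modulo $\pp'$. So neither $x$ nor $y$ is divisible by $p$, and the fixed points on the cycle are exactly the nodes. They form one orbit, of type $\frac1p(1,-e^2)$. Away from $D$ the quotient is $\HH^2/\Gamma$.

(2) There are $d_p/(pk)$ cusps, so $D$ has $d_p/p$ components and $d_p/p$ nodes. Thus $D^2=-d_p/p$. The Euler characteristic of $Z_p\setminus D$ is $d_p/15$, and $L^2$ is twice this number by Hirzebruch proportionality. Since $L\cdot D=0$, we obtain
$$c_1^2(Z_p)=d_p\Big(\frac2{15}-\frac1p\Big),\qquad c_2(Z_p)=d_p\Big(\frac1{15}+\frac1p\Big).$$
Noether's formula gives $\chi(\OO_{Z_p})=p(p^2-1)/120$, which is even. The irreducible lattice $\Gamma(\pp)$ has finite abelianization by Margulis' normal subgroup theorem, and it surjects onto $\pi_1(Z_p)$. So $b_1=0$.

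(3) A cusp form for $\Gamma$ is a series in the functions $e^{2\pi i(\xi z_1+\xi'z_2)}$, where $\xi\in\frac1{\sqrt5}R$ is totally positive. In the chart \eqref{chart}, this function is $u^{\mathrm{Tr}(\xi v_j)}v^{\mathrm{Tr}(\xi v_{j+1})}$. We have
$$\mathrm{Tr}(\xi v_j)\geq2\sqrt{\xi\xi'v_jv_j'}\geq2\sqrt{p/5}>2w.$$
So cusp forms of weight $2w$, regarded as sections of $wL$, vanish to order at least $2w$ along $D$. They have no common zero outside $D$, because $H$ is very ample.

For an irreducible curve $C\not\subset D$ this gives $L\cdot C\geq2D\cdot C$. Hence $K_{Z_p}\cdot C\geq\frac12L\cdot C>0$. For a component $C$ of $D$, adjunction gives $K_{Z_p}\cdot C=1$. Finally $c_1^2>0$, and the Nakai--Moishezon criterion applies.
\end{proof}

To let several primes vary independently, we take complete intersections. Put
$$a_n=\big(1+(2n-2)w\big)^2\,\frac{w^{2n-2}(2n)!}{15^n},\qquad c_n=\frac{w^{2n-2}(2n-2)!}{15^{n-1}}.$$

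\begin{prop}\label{ci}
Let $p_1,\dots,p_n\equiv1\pmod{120}$ be primes larger than $5w^2$. Let $G=\prod G_{p_i}$ and $d=|G|$. Then $G$ acts on an admissible surface $Z$ with ample canonical bundle such that
$$c_1^2(Z)/d=a_n-c_n\sum_{i=1}^n\frac1{p_i}.$$
The number $c_n$ is an integer, and the singular set of $Z/G$ consists of $c_n$ copies of the singular set of each $Z_{p_i}/G_{p_i}$.
\end{prop}

\begin{proof}
For $n=1$ take $Z=Z_{p_1}$. Let $n\geq2$ and $\Pi=\prod Z_{p_i}$. Denote by $L_i,D_i$ the pull-backs of $L,D$ from the $i$-th factor, and put $\Lambda=\sum L_i$. The sections of $H\boxtimes\dots\boxtimes H$ on $(X^*)^n$ pull back to a base point free subsystem of $|w\Lambda|$, whose members are $G$-invariant. Let $Z$ be the intersection of $2n-2$ general members. It is a smooth surface by Bertini's theorem.

A point of $\Pi$ has nontrivial stabilizer exactly when one of its coordinates does. Let $x\in Z_{p_i}$ have nontrivial stabilizer, and let $\Pi_x$ be the fiber over $x$ of the $i$-th projection. There are finitely many such fibers. By Bertini's theorem, $Z$ meets each of them transversally and avoids their pairwise intersections. At a point of $Z\cap\Pi_x$, the projection $Z\to Z_{p_i}$ is thus a local isomorphism, equivariant for the stabilizer of $x$. So the two singular points in the quotients have the same type. Moreover,
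\begin{equation}\label{count}
\#(Z\cap\Pi_x)=\frac{(2n-2)!}{2^{n-1}}\prod_{j\neq i}\frac{2w^2d_{p_j}}{15}=c_n\prod_{j\neq i}d_{p_j}.
\end{equation}
The group $\prod_{j\neq i}G_{p_j}$ acts freely on this set. This proves the last assertion.

By adjunction, $K_Z$ is the restriction of
$$K_\Pi+(2n-2)w\Lambda=\big(1+(2n-2)w\big)\Lambda-\sum D_i.$$
This is the sum of an ample class and a nef class, so $K_Z$ is ample. When we square it and multiply by $(w\Lambda)^{2n-2}$, the mixed terms vanish, because $L\cdot D=0$ on each factor. We have $\Lambda^{2n}=(2n)!\,d/15^n$, and \eqref{count} gives $D_i^2(w\Lambda)^{2n-2}=-c_nd/p_i$. The formula for $c_1^2(Z)$ follows.

The class $\Lambda$ is nef and big. By Kawamata--Viehweg vanishing, $H^k(\Pi,-t\Lambda)=0$ for $k<2n$ and $t>0$. The Koszul resolution of $\OO_Z$ then gives $H^k(\OO_Z)=H^k(\OO_\Pi)$ for $k=0,1$. So $Z$ is connected and $b_1(Z)=0$. The same resolution expresses $\chi(\OO_Z)$ as an integer combination of the products $\prod_i\chi(Z_{p_i},-tL)$, with $t\geq0$. By Riemann--Roch,
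$$\chi(Z_p,-tL)=\frac{d_p}{60}\big(1+4t(t+1)\big),$$
which is even. Hence $\chi(\OO_Z)$ is even. It is positive since $Z$ is of general type.
\end{proof}

\subsection{Elliptic modular surfaces}
For a prime $p\geq5$, let $E_p\to B_p$ be the elliptic modular surface of $\Gamma_1(p)$ \cite{Sh}. It has a zero section and a section $\sigma$ of order $p$. Its singular fibers lie over the $p-1$ cusps of $B_p$. In a local parameter $t$ at a cusp, $E_p$ is the smooth relatively minimal model of one of the following Tate curves, each of which occurs $(p-1)/2$ times:
\begin{itemize}
\item $\CC^*/t^{\ZZ}$, where $\sigma$ is a primitive $p$-th root of unity;
\item $\CC^*/t^{p\ZZ}$, where $\sigma=t^j$ with $p\nmid j$.
\end{itemize}
These give fibers of types $I_1$ and $I_p$. Thus $\chi(\OO_{E_p})=(p^2-1)/24$ and $c_1^2(E_p)=0$.

Translation by $\sigma$ acts freely on the smooth fibers. It also acts freely on the fibers $I_p$, whose components it permutes cyclically. On a fiber $I_1$ it fixes only the node, where it acts with opposite weights in coordinates with $uv=t$. So the singular set of $Q_p=E_p/\langle\sigma\rangle$ consists of $(p-1)/2$ points of type $\frac1p(1,-1)$.

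Theorem \ref{bound} does not allow arbitrarily many summands with $b^+>0$. We therefore combine the orbifolds $Q_{p_i}$ into a single one by fiber sums.

\begin{proof}[Proof of Proposition \ref{supply}]
\emph{Step 1. The construction.}
Let $\Sigma$ be a closed oriented surface of genus $n$. Choose disjoint simple closed curves $\alpha_1,\dots,\alpha_n:S^1\to\Sigma$ which are part of a basis $\alpha_i,\beta_i$ of $H_1(\Sigma;\ZZ)$. In $A=\Sigma\times S^1_t\times S^1_\theta$, with the product symplectic form, the tori
$$T_i=\{(\alpha_i(t),t,\theta)\}$$
are disjoint and symplectic. We trivialize their normal bundles $\theta$-invariantly.

Define a surjection $H_1(A;\ZZ)\to\ZZ_d$ by $\alpha_i\mapsto d/p_i$ and $\beta_1\mapsto1$, with all the other generators sent to zero. In the corresponding connected cover $\wt A=\wt\Sigma\times S^1_t\times S^1_\theta$, the preimage of $T_i$ has $d/p_i$ components. Each is a $p_i$-fold cover of $T_i$.

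Let $F_i$ be a smooth fiber of $Q_{p_i}$. It too has a $p_i$-fold cover, namely the corresponding fiber of $E_{p_i}$. The group $SL_2(\ZZ)$ is transitive on sublattices of a given prime index. So there is an orientation-preserving linear identification $F_i\cong T_i$ which matches the two covers. Let $V$ be the fiber sum of $A$ and all the $Q_{p_i}$ along these identifications. It has the required singular points.

The covers fit together to give an orbifold covering $\wt V\to V$ of degree $d$. Here $\wt V$ is the fiber sum of $\wt A$ with $d/p_i$ copies of $E_{p_i}$ for each $i$. After scaling the K\"ahler forms of the $E_{p_i}$ so that the areas of the tori agree, Gompf's theorem \cite{Go} makes $\wt V$ symplectic.

\smallskip
\emph{Step 2. Admissibility.}
The Euler characteristic and the signature are additive under sums along tori. Hence $c_1^2(\wt V)=0$, and
$$\chi_h(\wt V)=\sum_i\frac d{p_i}\cdot\frac{p_i^2-1}{24}$$
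is positive and even. In particular $b^+(\wt V)\geq3$.

The manifold $\wt V$ consists of a central piece, on which $S^1_\theta$ acts as a product, and of elliptic pieces. Each elliptic piece is attached along a single $3$-torus. Its vanishing cycles span the first rational homology of its fiber. Thus a class $a\in H^1(\wt V;\ZZ)$ vanishes on all these fibers, and in particular on the circle $S^1_\theta$.

It follows that $a$ is represented by a smooth map $f_a:\wt V\to S^1$ which is independent of $\theta$ on the central piece and constant on the elliptic fibers. We choose $f_a$ to depend only on the meridian coordinate near each separating $3$-torus. The choices on the pieces do represent $a$, since the pieces are glued in the pattern of a tree.

Given two classes $a,b$, a generic fiber of $(f_a,f_b):\wt V\to T^2$ avoids the separating $3$-tori and the singular elliptic fibers. It is a disjoint union of tori with trivial normal bundle, and it is Poincar\'e dual to $a\cup b$. Since $c_1(\wt V)$ is a basic class, the adjunction inequality \cite{KM} shows that it vanishes on each of these tori. So $c_1\cup a\cup b=0$.

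\smallskip
\emph{Step 3. Collapse.}
This is an orbifold case of the constructions in \cite{CG,PP}, and we give it directly. Cut $V$ into pieces of two kinds.

The \emph{circle pieces} are $A$ minus neighborhoods of the $T_i$, and the preimages in the $Q_{p_i}$ of small discs around the cusps. The first carries the action of $S^1_\theta$. The others carry the action of $S^1\subset\CC^*$ in the Tate model, which extends over the singular fiber and commutes with $\sigma$. We make these actions effective. The remaining \emph{torus pieces} are smooth torus bundles with a zero section over compact surfaces with boundary. They have flat connections with holonomy in $SL_2(\ZZ)$.

Each cutting hypersurface is a torus bundle over a circle with unipotent monodromy, on which the circle acts freely by translations. It has coordinates $x\in\RR$ and $y,\theta\in\RR/\ZZ$, with
$$(x,y,\theta)\sim(x+1,y,\theta-ky)$$
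for some $k\in\ZZ$, in which $\partial_x$ is horizontal and $\partial_\theta$ generates the action. The forms $dx$, $dy$ and $\eta=d\theta+kx\,dy$ are globally defined. Let $r$ be a collar coordinate, and let $\delta>0$ be small.

On a torus piece use $g_B+\delta^2h$, where $g_B$ is a base metric and $h$ is a smooth family of flat fiber metrics. The flat connection gives the orthogonal splitting. We choose the data so that near the boundary the metric is
$$dr^2+dx^2+\delta^2(dy^2+\eta^2).$$
The curvature is independent of $\delta$, as one sees by rescaling the fiber coordinates locally. The volume is $O(\delta^2)$.

On a circle piece $U$, fix an invariant metric which equals $dr^2+dx^2+dy^2+\eta^2$ near the boundary. Let $\xi$ be the Killing field of the action. Identify $U$ with the quotient of $U\times S^1$ by the diagonal action, where the second factor has length $\lambda$, and $\delta^2=\lambda^2/(1+\lambda^2)$. By O'Neill's formula, the quotient metrics have sectional curvature bounded below independently of $\lambda$. Their volume forms are $\lambda(\lambda^2+|\xi|^2)^{-1/2}$ times the original one, so their volumes tend to zero. Near the boundary they equal
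$$dr^2+dx^2+dy^2+\delta^2\eta^2.$$

Finally, join the two kinds of pieces by collars of length $|\log\delta|+2$, with metric
$$dr^2+dx^2+e^{-2\psi(r)}dy^2+\delta^2\eta^2.$$
Here $\psi$ increases from $0$ to $|\log\delta|$, is constant near the ends, and has $\psi'$ and $\psi''$ uniformly bounded. Up to sign, the nonzero structure functions of the orthonormal coframe $dr,\ dx,\ e^{-\psi}dy,\ \delta\eta$ are $\psi'$ and $k\delta e^\psi$. These and their first derivatives are uniformly bounded, and therefore so is the curvature. The collars have volume $O(\delta|\log\delta|)$. Letting $\delta\to0$ shows that $V$ collapses.
\end{proof}

\subsection{The Yamabe invariants of the examples}

\begin{proof}[Proof of Theorem \ref{values}]
Let $p_1,\dots,p_n\equiv1\pmod{120}$ be primes larger than both $5w^2$ and $6c_n$. Take $Z$, $G$ and $d$ from Proposition \ref{ci}. Each $2p_i$ divides $d$, so Proposition \ref{supply} provides an orbifold $V$ for this value of $d$.

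The singular points of $Z/G$ of orders $2$, $3$ and $5$ form copies of the balanced collection \eqref{six}. For each $i$, the orbifold $Z/G$ also has $c_n$ points of type $\frac1{p_i}(1,-e_i^2)$, with $e_i^2=e_i+1$. The orbifold $V$ has $3m_i$ points of type $\frac1{p_i}(1,-1)$, where $m_i=(p_i-1)/6\geq c_n$.

By Proposition \ref{balance}, adding suitable orbifolds $W_{p_i,q}$ to $Z/G\sqcup V$ gives a balanced orbifold. Theorem \ref{general} shows that its orbifold sums have the stated Yamabe invariant. The assertions about $a_1$, $c_1$ and the growth of $a_n$ follow from the formulas for $a_n$ and $c_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{accum}]
By Dirichlet's theorem there are infinitely many primes $p\equiv1\pmod{120}$. Letting $p_n,\dots,p_1$ tend to infinity in turn shows that $a_n$ lies in the $n$-th derived set of $\YY$.

We claim that in every interval $(-\varepsilon,0)$, the numbers $-\sum_{i=1}^n1/p_i$ formed with large primes $p_i\equiv1\pmod{120}$ contain a subset of order type $\omega^n$. This is clear for $n=1$. For $n>1$, choose such primes $q_1<q_2<\cdots$ with $1/q_1<\varepsilon$. Taking $p_1=q_j$ and using induction, we place a copy of $\omega^{n-1}$ in each interval $(-1/q_{j-1},-1/q_j)$. This proves the claim.

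Hence $\YY\cap(a_n-1,a_n)$ contains a subset of order type $\omega^n$. Since $a_n\to\infty$, infinitely many of these intervals are disjoint. The union of the corresponding subsets has order type $\omega^\omega$.
\end{proof}

\end{document}
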